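# On the equation $f(\alpha^{n_1},\ldots,\alpha^{n_r},y)=0$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\alpha\ne0$ be an algebraic number, not a root of unity. We prove that a cover of $\mathbf G_m^r$ which stays irreducible under pull-back by isogenies has irreducible fibres above the points $(\alpha^{n_1},\ldots,\alpha^{n_r})$, except for exponents in finitely many hyperplanes. Consequently, for every $f$ monic in $y$, the solutions of the title equation in a number field come from finitely many identities. This answers a question of Ghioca and Scanlon. It also proves the degeneracy of integral points predicted by Vojta for ramified covers of tori, over all rings of $S$-integers of unit rank one.

&nbsp;

A conjecture of Vojta predicts that the integral points on a ramified cover of $\mathbf G_m^r$ are not Zariski-dense. For $r=1$ this follows from Siegel's theorem, and the corresponding form of Hilbert's irreducibility theorem is well understood (see [D] and the recent [SS]). For $r\ge2$ much less is known, even when all the coordinates are powers of a single number. For instance, Ghioca and Scanlon asked for the solutions of
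$$F(y)=c_1p^{n_1}+\cdots+c_rp^{n_r},$$
where the polynomial $F$, the prime $p$ and the $c_i$ are given (see [FMZ, §1.2]). This equation arises in the dynamical Mordell–Lang problem in characteristic $p$, and in [CGSZ] the case $r\ge3$ is described as beyond the known methods.

The partial results are of several kinds. Corvaja and Zannier [CZ1] treated $S$-unit points tending to the origin whose coordinates have logarithms of comparable size. Perfect powers with four nonzero digits are studied in [CZ2], [BBM] and [DNR]. For arbitrary covers, Zannier [Z] proved irreducibility of the fibres above a suitable coset of finite index in a dense cyclic group. Fuchs, Mantova and Zannier [FMZ] settled the function field analogue, in which $p$ is replaced by a variable.

Here we treat all covers, and all exponents, for the powers of a fixed number. Throughout, $K$ is a number field and $\alpha\in K^*$ is not a root of unity. We write $X=(X_1,\ldots,X_r)$, $X^e=(X_1^e,\ldots,X_r^e)$ and $\alpha^n=(\alpha^{n_1},\ldots,\alpha^{n_r})$.

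**Theorem 1.** *Let $f\in K[X,Y]$ be such that $f(X^e,Y)$ is irreducible in $\overline K(X)[Y]$ for every $e\ge1$. Then $f(\alpha^n,Y)$ is irreducible over $K$ for all $n\in\mathbf Z^r$ outside a finite union of affine hyperplanes.*

The hypothesis is condition (PB) of [Z]. As observed there, it is necessary if the conclusion is to hold over every number field. Without it we can still describe all the solutions. For an integer $r\times s$ matrix $A$, let $T^A$ denote the vector with coordinates $\prod_jT_j^{A_{ij}}$.

**Theorem 2.** *Let $f\in K[X_1^{\pm1},\ldots,X_r^{\pm1}][Y]$ be monic in $Y$. The solutions $(n,y)\in\mathbf Z^r\times K$ of $f(\alpha^n,y)=0$ form a finite union of families*
$$n=b+Am,\qquad y=g(\alpha^m),\qquad m\in\mathbf Z^s.$$
*Here $0\le s\le r$, $b\in\mathbf Z^r$, $A$ is an integer $r\times s$ matrix of rank $s$, and $g\in K[T_1^{\pm1},\ldots,T_s^{\pm1}]$ satisfies $f(\alpha^bT^A,g(T))=0$ identically.*

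The equation of Ghioca and Scanlon is the case where $f$ is a constant multiple of $F(Y)-\sum c_iX_i$. We also obtain Vojta's prediction for rings such as $\mathbf Z[1/p]$ or the integers of a real quadratic field.

**Corollary.** *Let $S$ be a finite set of places of $K$, containing the archimedean ones, such that $\mathcal O_S^*$ has rank one. Then no set of $S$-integral points is Zariski-dense on any of the following varieties over $K$:*

*(i) a normal, geometrically irreducible variety $V$ with a finite surjective ramified morphism $\pi:V\to\mathbf G_m^r$;*

*(ii) $\mathbf P^r\setminus D$, where $D$ is the union of $r+1$ hypersurfaces over $K$ with empty intersection, and is not a union of $r+1$ hyperplanes.*

These statements will follow from a local theorem, valid for groups of any rank. We normalize the absolute values of $K$ so that the product formula holds and $h(x)=\sum_u\log^+|x|_u$ is the absolute height.

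**Theorem 3.** *Let $v$ be a place of $K$, let $\Gamma\subset K^*$ be a finitely generated group, and for $c>0$ put $\Gamma_c=\{\gamma\in\Gamma:\log|\gamma|_v\le-c\,h(\gamma)\}$. Let $f\in K[Z_1,\ldots,Z_r,Y]$ be absolutely irreducible and monic in $Y$, and suppose that $f(0,Y)$ has simple roots. Then $f(\zeta,Y)$ is irreducible over $K$ for all $\zeta\in\Gamma_c^r$ outside a finite union of translates of proper subtori.*

In contrast with [CZ1], no relation is imposed between the sizes of the coordinates of $\zeta$. When these sizes differ, the coefficients of the relevant Puiseux expansions generate number fields which vary with $\zeta$, so the Subspace Theorem cannot be applied to them.

Our way around this is as follows. We group the coordinates by order of magnitude, as is done over function fields in [FMZ]. We then twist the cover once for each group (twisting is a familiar device from inverse Galois theory). This reduces the problem to a product of covers, each with a rational point above the origin. For such a product we construct an auxiliary function in the manner of Runge's method, as developed by Bombieri [B]. We use several points at once and conclude by the Product Theorem, as in [FW]. The results are ineffective.

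*Preliminaries.* For a polynomial or vector $P$, let $|P|_u$ be the maximum absolute value of its coefficients, and let $h(P)=\sum_u\log|P|_u$. For a point of affine space, $h$ denotes the affine height. For a multi-index $i$, let $|i|$ be the sum of its entries. We need three known results.

**Product Theorem** ([F, §3], [E2]). *Given $N\ge2$, positive integers $k_1,\ldots,k_N$ and $\varepsilon>0$, there is $C$ with the following property. Let $d_1,\ldots,d_N$ be positive integers with $d_\tau\ge Cd_{\tau+1}$. Let $P\ne0$ be a polynomial over $K$ in $N$ blocks of variables, of degree at most $d_\tau$ in the $\tau$-th block, which has $k_\tau$ variables. Suppose that all derivatives $\partial^jP$ with $\sum_\tau|j_\tau|/d_\tau\le\varepsilon$ vanish at a $K$-rational point $(\xi_1,\ldots,\xi_N)$. Then, for some $\tau$, there is a polynomial $Q\ne0$ over $K$ in the $\tau$-th block with*
$$Q(\xi_\tau)=0,\qquad\deg Q\le C,\qquad d_\tau h(Q)\le C\,(h(P)+d_1+\cdots+d_N).$$

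The references give a proper subvariety through $\xi_\tau$ with such bounds for its degree and height, defined over an extension of bounded degree. One obtains $Q$ by specializing its Chow form and multiplying conjugates.

**Unit Theorem** ([E1, Thm. 1]). *Let $S$ be a finite set of places containing the archimedean ones, and fix $l\ge1$. There are only finitely many points $x=(x_0:\cdots:x_l)$ with $S$-integer coordinates such that $\sum x_i=0$, no proper nonempty subsum vanishes, and $\sum_i\sum_{u\in S}\log|x_i|_u\le\frac12h(x)$.*

**Siegel's Lemma** ([BV]; see [BG, §2.9]). *Let a subspace of $\overline K^{\,l}$ be defined over $K$ and cut out by at most $l/2$ linear equations with algebraic coefficients, each of height at most $H$. Then it contains a nonzero vector of $K^l$ of height at most $H+\log l+O_K(1)$.*

We shall also use the following version of Eisenstein's theorem.

**Lemma 1.** *Let $g\in K[W_1,\ldots,W_k,Y]$ be monic in $Y$, of total degree at most $D$, with discriminant $\Delta(W)$. Let $a\in K^k$ satisfy $\Delta(a)\ne0$. There are numbers $A_u\ge1$ with*
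$$\sum_u\log A_u\ll_{K,k,D}1+h(g)+h(a)$$
*such that, for every place $u$, each root $\sum_iy_i(W-a)^i\in\overline{K_u}[[W-a]]$ of $g$ satisfies $|y_i|_u\le A_u^{|i|+1}$.*

*Proof.* Let $B_u$ be the maximum of $1$, $|g|_u$, the $|a_j|_u$ and $|\Delta(a)|_u^{-1}$, doubled if $u$ is archimedean. Put $b=g_Y(a,y_0)$. Then $y_0$, $b$, $b^{-1}$ and the Taylor coefficients of $g$ at $(a,y_0)$ are all bounded by $B_u^{O(1)}$.

Substitute $W=a+b^2W'$, $Y=y_0+bY'$ and divide by $b^2$. The equation $g=0$ becomes $Y'=H(W',Y')$. Here $H$ has coefficients bounded by $B_u^{O(1)}$, and contains neither a constant term nor the monomial $Y'$.

By induction, the coefficient of $W'^i$ in the solution is a universal polynomial of degree at most $2|i|-1$ in the coefficients of $H$. This polynomial has nonnegative integer coefficients. Their sum is $e^{O(|i|)}$, because the solution converges near $0$ when all the allowed coefficients of $H$ equal $1$. So we may take for $A_u$ a fixed power of $B_u$. ∎

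Now fix a finite set $S$ of places containing $v$ and the archimedean places, and put $\lambda(x)=(\log|x|_u)_{u\in S}$. We work with sequences indexed by $n\to\infty$, and usually omit the index. Let $L\to\infty$. We call a sequence $\xi\in(\mathcal O_S^*)^k$ *regular of size $L$* if the vectors $\lambda(\xi_j)/L$ converge, and their limits are linearly independent over $\mathbf Q$ and have negative $v$-coordinate.

**Lemma 2.** *Let $\xi$ be regular of size $L$, and let $C$ be given. There is $\eta>0$ such that, for large $n$, no nonzero polynomial $Q$ over $K$ with $\deg Q\le C$ and $h(Q)\le\eta L$ vanishes at $\xi$.*

*Proof.* Otherwise, along a subsequence, we have relations $\sum_{i\in I}q_i\xi^i=0$, with $I$ fixed and no vanishing proper subsum, where the $q_i$ are nonzero algebraic integers of height $o(L)$. Put $x_i=q_i\xi^i$. By the product formula, $\sum_i\sum_{u\in S}\log|x_i|_u=o(L)$. By regularity, $h(x_i/x_{i'})\gg L$ for $i\ne i'$. This contradicts the Unit Theorem. ∎

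The Diophantine part of the argument is contained in the next statement.

**Proposition.** *Let $L_1\to\infty$ and $L_t=o(L_{t+1})$ for $1\le t<s$. For $t=1,\ldots,s$, let $\xi_t\in(\mathcal O_S^*)^{k_t}$ be regular of size $L_t$. Let $g_t\in K[W_t,Y_t]$ be a polynomial depending on $n$, where $W_t$ is a block of $k_t$ variables. Assume that:*

*(a) $g_t$ is absolutely irreducible, and monic of fixed degree $\nu_t$ in $Y_t$;*

*(b) $g_t$ has bounded total degree, and $h(g_t)=o(L_t)$;*

*(c) $g_t(0,Y_t)$ has simple roots, one of which lies in $K$.*

*Then for large $n$ the algebra $K[Y_1,\ldots,Y_s]/(g_1(\xi_1,Y_1),\ldots,g_s(\xi_s,Y_s))$ is a field.*

*Proof.* Put $\nu=\prod\nu_t$ and $k=\sum k_t$. We may assume $\nu\ge2$.

By (c), $g_t$ has $\nu_t$ roots in $\overline K[[W_t]]$, one of which lies in $K[[W_t]]$. A *branch* is a choice of one root for each $t$. Single out one branch with coefficients in $K$, and let $\mathcal B$ be the set of the other $\nu-1$ branches. Then $\mathcal B$ is stable under $\mathrm{Gal}(\overline K/K)$.

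Fix an embedding $\overline K\subset\overline{K_v}$. By Lemma 1 with $a=0$, the roots of $g_t$ converge $v$-adically at $\xi_t$ for large $n$. Their values are distinct, by Lemma 2 applied to the discriminant. Hence evaluation is a bijection from the branches to the $\nu$ solutions in $\overline K^{\,s}$ of the system $g_t(\xi_t,Y_t)=0$.

Suppose that the conclusion fails for infinitely many $n$. For each such $n$ the Galois group has at least two orbits on the solutions. So *there is an orbit $\Omega$ consisting entirely of values of branches in $\mathcal B$.*

*Choice of parameters.* Give the variable corresponding to a coordinate $z$ of $\xi_t$ the weight $l=-\log|z|_v$. By regularity there is $c_1\ge1$ such that, for large $n$,
$$L_t/c_1\le l\le c_1L_t,\qquad\big|\log|z|_u\big|\le c_1l\quad(u\in S).$$
Choose $\delta\in(0,1)$ with $\kappa:=(1-1/\nu)(1+\delta)^k<1$. Put
$$\varepsilon_0=\frac{\delta}{2|S|},\qquad E=\Big(\frac{2c_1}{\varepsilon_0}+1\Big)^{|S|},$$
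and fix $m\ge2$ with $\kappa^mE<1/4$.

Two small numbers $\varepsilon,\eta\in(0,1)$ will be chosen later, in this order. Take $m$ large values of $n$ for which the conclusion fails, with corresponding sets $\mathcal B_1,\ldots,\mathcal B_m$ and $\Omega_1,\ldots,\Omega_m$. List their blocks consecutively, with an index $\tau=1,\ldots,N=ms$, giving each block its own variables. We can choose these values of $n$ so that
$$L_1\ge1/\eta,\qquad L_\tau\le\eta L_{\tau+1},\qquad h(g_\tau)\le\eta L_\tau.$$
Finally, $T$ will be a parameter which is large in terms of all these data. Implied constants below may depend on $m$ and on the original sequences. They do not depend on $\varepsilon$, $\eta$, $T$ or the chosen values of $n$.

Write $x=(W_1,\ldots,W_N)$, a set of $mk$ variables, and $\xi=(\xi_1,\ldots,\xi_N)$. Let $\|i\|$ be the weight of the monomial $x^i$. Then
$$|\xi^i|_v=e^{-\|i\|},\qquad\sum_\tau L_\tau|i_\tau|\le c_1\|i\|,\qquad|i|\le c_1\eta\|i\|.\tag1$$

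Let $M(T)$ be the number of $i\in\mathbf N^{mk}$ with $\|i\|\le T$. It is asymptotic to a constant times $T^{mk}$. For these $i$ we have $\lambda(\xi^i)\in[-c_1T,c_1T]^S$. So there is a set $R$ of at least $M(T)/E$ of them such that the vectors $\lambda(\xi^i)$, $i\in R$, lie in a cube of side $\varepsilon_0T$. Fix $i_0\in R$.

*The auxiliary function.* We look for a nonzero polynomial
$$\Phi(x,Y)=\sum_{i\in R}\ \sum_{0\le J_\tau<\nu_\tau}p_{iJ}\,x^iY^J,\qquad p_{iJ}\in K,$$
such that, for every $\varphi\in\mathcal B_1\times\cdots\times\mathcal B_m$, the series $\Phi(x,\varphi(x))$ has no terms of weight at most $(1+\delta)T$.

There are $\nu^m|R|$ unknowns and $(\nu-1)^mM((1+\delta)T)$ equations. The ratio of the second number to the first is at most $\kappa^mE+o(1)<1/2$. The Galois group permutes the equations, so their solution space is defined over $K$.

Let $A_{\tau,u}$ be given by Lemma 1 for $g_\tau$ and $a=0$. Then $\sum_u\log A_{\tau,u}=O(\eta L_\tau)$. At a place $u$, every conjugate of the coefficient of $x^i$ in $\varphi^J$ is bounded by
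$$\prod_\tau A_{\tau,u}^{|i_\tau|+\nu_\tau},\tag2$$
multiplied by $\nu^{|i|}$ if $u$ is archimedean. By (1), each equation has height $O(\eta T)$. Siegel's Lemma gives a solution $p=(p_{iJ})$ with $h(p)=O(\eta T)$.

*Vanishing at $\xi$.* Pick $y\in\Omega_1\times\cdots\times\Omega_m$. Let $\psi=(\psi_\tau)$ be the power series in $x-\xi$ determined by $g_\tau(W_\tau,\psi_\tau)=0$ and $\psi(\xi)=y$. Let $a_j\in K(y)$ be the coefficient of $(x-\xi)^j$ in $\Phi(x,\psi(x))$. We claim that, if $\varepsilon$ and $\eta$ are small enough,
$$a_j=0\qquad\text{whenever }\|j\|\le\varepsilon T.\tag3$$

Let $|a_j|_u^*$ be the largest absolute value of a $K$-conjugate of $a_j$ in $\overline{K_u}$. Expand each $x^i$ at $\xi$, and apply Lemma 1 with $a=\xi_\tau$, where now $\sum_u\log A_u=O(L_\tau)$. Summed over all places, the contributions are as follows.

- The coefficients of $\psi^J$ and the factors $\xi^{-j'}$, with $j'\le j$, contribute $O\big(\sum_\tau L_\tau(|j_\tau|+1)\big)=O(\varepsilon T)$.
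- The binomial coefficients and the number of terms contribute $O(\eta T)$, by (1).

Also, for $i\in R$ we have $|\xi^i|_u\le e^{\varepsilon_0T}|\xi^{i_0}|_u$ if $u\in S$, and $|\xi^i|_u=1$ otherwise. Therefore
$$\sum_{u\ne v}\log|a_j|_u^*\le\sum_{u\ne v}\big(\log|p|_u+\log|\xi^{i_0}|_u\big)+|S|\varepsilon_0T+O((\varepsilon+\eta)T).\tag4$$

At $v$ we do better. Every conjugate of $y$ lies in $\Omega_1\times\cdots\times\Omega_m$, so it equals $\varphi(\xi)$ for some $\varphi\in\mathcal B_1\times\cdots\times\mathcal B_m$. The corresponding conjugate of $\psi$ is the Taylor expansion of $\varphi$ at $\xi$. By construction, and by (1) and (2),
$$\Phi(x,\varphi(x))=\sum_{\|i\|>(1+\delta)T}b_ix^i,\qquad|b_i|_v\le|p|_v\,e^{O(\eta\|i\|)}.$$
The corresponding conjugate of $a_j$ is $\sum_ib_i\binom ij\xi^{i-j}$. By (1), its general term is at most
$$|p|_v\,e^{-|i|}\exp\big(\|j\|-(1-O(\eta))\|i\|\big).$$
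Since $\sum_ie^{-|i|}=O(1)$ and $\log|\xi^{i_0}|_v\ge-T$, we obtain
$$\log|a_j|_v^*\le\log|p|_v+\log|\xi^{i_0}|_v-\delta T+O((\varepsilon+\eta)T).\tag5$$

Suppose $a_j\ne0$. The product formula for its norm gives $\sum_u\log|a_j|_u^*\ge0$. Adding (4) and (5), we find
$$0\le h(p)-\delta T/2+O((\varepsilon+\eta)T).$$
This is false for a suitable $\varepsilon$, which we now fix, and all small $\eta$. So (3) holds.

*The zero estimate.* The polynomials $g_\tau$ are absolutely irreducible and involve disjoint sets of variables. Hence $K[x,Y]/(g_1,\ldots,g_N)$ is a domain. It is free over $K[x]$, with basis the $Y^J$. So the norm $P\in K[x]$ of $\Phi$, that is, the determinant of multiplication by $\Phi$, is nonzero.

The degree of $P$ in $W_\tau$ is at most $d_\tau=\lfloor c_2T/L_\tau\rfloor$, for a suitable $c_2=O(1)$. Its height is at most $\nu^mh(p)+o(T)=O(\eta T)$.

At $\xi$, the polynomial $P$ is a product of $\nu^m$ power series, one of which is $\Phi(x,\psi(x))$. By (3), $\partial^jP(\xi)=0$ whenever $\|j\|\le\varepsilon T$. In particular this holds whenever $\sum_\tau|j_\tau|/d_\tau\le\varepsilon/(c_1c_2)$.

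Let $C$ be given by the Product Theorem for the value $\varepsilon/(c_1c_2)$. It does not depend on $\eta$. We have $d_\tau/d_{\tau+1}\ge1/(2\eta)$ and $\sum d_\tau=O(\eta T)$. So for small $\eta$ some $\xi_\tau$ is a zero of a nonzero polynomial of degree at most $C$ and height $O(C\eta L_\tau)$. If $\eta$ is small enough and the chosen values of $n$ are large enough, this contradicts Lemma 2. ∎

In the remaining proofs we use a standard fact on specialization. An inclusion of finite algebras over $K(Z)$, or a decomposition of one as a direct product, persists under all specializations of $Z$ outside some hypersurface.

*Proof of Theorem 3.* We may enlarge $K$ and $\Gamma$, changing $c$ if necessary. So we assume that $f(0,Y)$ splits over $K$ and that $\Gamma=\mathcal O_S^*$, with $v\in S$. The roots $\theta_1,\ldots,\theta_d$ of $f$ then lie in $K[[Z]]$ and have distinct constant terms.

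By Laurent's theorem [L], the Zariski closure of a subset of $\Gamma^r$ is a finite union of translates of subtori. Hence, if the theorem fails, the exceptional points are Zariski-dense. We can then choose a sequence $\zeta$ of exceptional points such that every hypersurface contains only finitely many terms. The height of each coordinate tends to infinity.

After passing to a subsequence, we can split the coordinates into blocks $\zeta_1,\ldots,\zeta_s$ with the following properties. There are $L_1\to\infty$ and $L_t=o(L_{t+1})$ such that, for each coordinate $\zeta_{tj}$ of $\zeta_t$, the vector $\lambda(\zeta_{tj})/L_t$ tends to a nonzero limit $\omega_{tj}$. This limit has negative $v$-coordinate, because $\zeta_{tj}\in\Gamma_c$. From now on $Z_1,\ldots,Z_s$ denote the corresponding blocks of variables.

*Twisting.* For $0\le t\le s$, let $\theta_j^{(t)}$ be obtained from $\theta_j$ by setting $Z_{t+1},\ldots,Z_s$ equal to $0$. By interpolation, choose $q\in K[Y]$ such that the $d!$ numbers $\sum_jq(\theta_j(0))\,\theta_{\sigma(j)}(0)$ are distinct, as $\sigma$ runs over the permutations of $\{1,\ldots,d\}$. For $1\le t\le s$ put
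$$\beta_{t,\sigma}=\sum_{j=1}^dq\big(\theta_j^{(t-1)}\big)\,\theta_{\sigma(j)}^{(t)},\qquad\beta_t=\beta_{t,\mathrm{id}}.$$

The product $\prod_\sigma(Y-\beta_{t,\sigma})$ is symmetric in the $\theta_j^{(t-1)}$, and separately in the $\theta_j^{(t)}$. So it lies in $K[Z_1,\ldots,Z_t,Y]$. Let $G_t$ be its monic irreducible factor with root $\beta_t$. We record three facts.

1. $G_t(0,Y)$ has simple roots, by the choice of $q$.
2. $G_t(Z_1,\ldots,Z_{t-1},0,Y)$ has the root $\rho_t=\sum_jq(\theta_j^{(t-1)})\,\theta_j^{(t-1)}$, which lies in $K[Z_1,\ldots,Z_{t-1}]$ by symmetry. This root is simple, by 1.
3. All the $\theta_j$ lie in $K(Z,\beta_1,\ldots,\beta_s)$.

To prove 3, consider an automorphism of $\overline{K(Z)}$ over $K(Z)$ fixing $\beta_t$ and all the $\theta_j^{(t-1)}$. It permutes the $\theta_j^{(t)}$ by some $\sigma$, and then $\beta_{t,\sigma}=\beta_t$, so $\sigma=\mathrm{id}$. Since $\theta_j^{(0)}\in K$, the assertion follows by induction on $t$.

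*Passing to regular sequences.* Fix $t$. Let $\Lambda$ be the $\mathbf Q$-span of the $\omega_{tj}$, and let $k_t=\dim_{\mathbf Q}\Lambda$. Let $\ell\in\mathrm{Hom}(\Lambda,\mathbf R)$ be minus the $v$-coordinate. It lies in the open cone of functionals which are positive on all the $\omega_{tj}$. This cone therefore contains a basis of $\mathrm{Hom}(\Lambda,\mathbf Q)$ in which $\ell$ has positive coordinates.

Let $(\omega_i')$ be the dual basis, divided by a suitable positive integer. Then $\ell(\omega_i')>0$, and $\omega_{tj}=\sum_ia_{ji}\omega_i'$ with positive integers $a_{ji}$. The $\omega_i'$ lie in the real span of the lattice $\lambda(\Gamma)$. So there are $\xi_{ti}\in\Gamma$ with $\lambda(\xi_{ti})=L_t\omega_i'+O(1)$. The sequence $\xi_t=(\xi_{ti})_i$ is regular of size $L_t$, and
$$\zeta_{tj}=\gamma_j\,\xi_t^{a_j},\qquad h(\gamma_j)=o(L_t),$$
where $a_j=(a_{ji})_i$. With a block $W$ of $k_t$ variables, define
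$$g_t(W,Y)=G_t\big(\zeta_1,\ldots,\zeta_{t-1},(\gamma_jW^{a_j})_j,Y\big).$$
Then $g_t(\xi_t,Y)=G_t(\zeta_1,\ldots,\zeta_t,Y)$. Condition (b) of the Proposition is clear. Condition (c) holds for large $n$, by facts 1 and 2 and the choice of $\zeta$.

For (a), take new variables $U_j$, put $F=K(Z_1,\ldots,Z_{t-1},U)$, and consider
$$\widetilde G=G_t\big(Z_1,\ldots,Z_{t-1},(U_jW^{a_j})_j,Y\big)\in F[W,Y].$$
Through $Z_{tj}=U_jW^{a_j}$, the field $F(W)$ is purely transcendental over $K(Z_1,\ldots,Z_t)$. Hence $\widetilde G$ is irreducible over $F$. The hypersurface $\widetilde G=0$ has the smooth $F$-rational point $(0,\rho_t)$, so $\widetilde G$ is absolutely irreducible.

By the Bertini–Noether theorem, $\widetilde G$ remains absolutely irreducible when $(Z_1,\ldots,Z_{t-1},U)$ is specialized outside a hypersurface. For large $n$ this applies to $(\zeta_1,\ldots,\zeta_{t-1},\zeta_t)$. The resulting polynomial is $g_t$ with each variable $W_i$ replaced by $\xi_{ti}W_i$. This proves (a).

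*Conclusion.* Let
$$\mathcal A=K(Z)[Y_1,\ldots,Y_s]/\big(G_1(Z,Y_1),\ldots,G_s(Z,Y_s)\big).$$
This is a product of fields, one of which is $K(Z,\beta_1,\ldots,\beta_s)$. By the Proposition, its specialization at $\zeta$ is a field for all large $n$. So there is only one factor, and by fact 3 the algebra $\mathcal A$ contains $K(Z)[Y]/(f)$. For large $n$, therefore, $K[Y]/(f(\zeta,Y))$ embeds in a field. Thus $f(\zeta,Y)$ is irreducible, a contradiction. ∎

*Proof of Theorem 1.* Fix a place $v$ with $|\alpha|_v<1$. If a nonzero Laurent polynomial vanishes at $\alpha^n$, two of its terms have comparable $v$-adic size. This confines $n$ to finitely many hyperplanes. So it suffices to show that the exceptional points $\alpha^n$ are not Zariski-dense. Suppose that they are.

After multiplying $Y$ by the leading coefficient, we may assume $f$ monic in $Y$. Let $\Delta(X)$ be its discriminant. By regular subdivision of fans [Fu, §2.6], $\mathbf R^r$ is covered by finitely many cones with two properties. Each is generated by a basis of $\mathbf Z^r$. On each, one fixed exponent $i$ of $\Delta$ minimizes the scalar product $i\cdot n$ among all the exponents of $\Delta$.

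One of these cones contains the exponents of a dense set of exceptional points. Make the corresponding monomial change of variables, which preserves the hypothesis, and rescale $Y$ by a monomial. We may then assume that $f\in K[X,Y]$ is monic, that $n\in\mathbf N^r$, and that $\Delta$ is a monomial times a polynomial with nonzero constant term.

By the Abhyankar–Jung theorem (see [PR]), there is then $e\ge1$ such that $f(Z^e,Y)$ splits into linear factors over $\overline K[[Z]]$. Some residue class $n=b+em$, $m\in\mathbf N^r$, contains a dense set of exceptions. The polynomial $f_1=f(\alpha^bZ^e,Y)$ is absolutely irreducible by hypothesis, and it has distinct roots $\theta_1,\ldots,\theta_d\in\overline K[[Z]]$.

Choose a linear differential operator $\partial$ with constant integer coefficients such that the series $\partial\theta_j$ have distinct constant terms. Then $\partial\theta_1$ lies in $K(Z,\theta_1)$, and its conjugates, even over $\overline K(Z)$, are the $d$ distinct series $\partial\theta_j$. So it generates $K(Z,\theta_1)$.

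The coefficients of $\prod_j(Y-\partial\theta_j)$ lie in $K(Z)\cap\overline K[[Z]]$, so they have a common denominator $Q\in K[Z]$ with $Q(0)\ne0$. The polynomial $f_2=\prod_j(Y-Q\,\partial\theta_j)$ satisfies the hypotheses of Theorem 3.

For $\Gamma=\alpha^{\mathbf Z}$ and small $c$, the set $\Gamma_c$ contains all the nonnegative powers of $\alpha$. Hence $f_2(\alpha^m,Y)$ is irreducible for all $m\in\mathbf N^r$ such that $\alpha^m$ lies outside a hypersurface. Since $f_1$ and $f_2$ define the same extension of $K(Z)$, the same holds for $f_1$. This is a contradiction. ∎

*Proof of Theorem 2.* We argue by induction on $r$, the case $r=0$ being trivial. Choose $e$ for which $f(X^e,Y)$ has the greatest possible number of irreducible factors in $\overline K(X)[Y]$, counted with multiplicity. It suffices to treat one residue class $n=b+em$.

The monic absolutely irreducible factors of $f(\alpha^bX^e,Y)$ have Laurent polynomial coefficients over some number field $K'$. By the choice of $e$, each of them, multiplied by a monomial, satisfies the hypothesis of Theorem 1 over $K'$. So, for $m$ outside finitely many hyperplanes, every solution $y\in K$ comes from a linear factor $Y-g(X)$.

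If $g$ is defined over $K$, this factor gives a family of the stated shape. If not, then $g(\alpha^m)\in K$ implies $(g-g')(\alpha^m)=0$ for some conjugate $g'\ne g$. This again confines $m$ to finitely many hyperplanes.

The integer points of each remaining hyperplane lie in a set $b'+A'\mathbf Z^{r-1}$, with $A'$ of rank $r-1$. We conclude by applying the inductive hypothesis to $f(\alpha^{b'}T^{A'},Y)$. ∎

*Proof of the Corollary.* Let $\alpha$ generate a subgroup of finite index in $\mathcal O_S^*$.

(i) The image under $\pi$ of a set of $S$-integral points lies in finitely many cosets of $(\alpha^{\mathbf Z})^r$. If the set is dense, we may assume after a translation that the points above $(\alpha^{\mathbf Z})^r$ are dense.

Choose a regular function on $V$ generating $K(V)$ over $K(X)$, and apply Theorem 2 to its minimal polynomial. By density, some family has $s=r$. The corresponding identity embeds $\overline K(V)$, over $\overline K(X)$, in the function field of the unramified cover $T\mapsto\alpha^bT^A$. Since $V$ is normal, $\pi$ is unramified, a contradiction.

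(ii) Take forms $F_0,\ldots,F_r$ of the same degree defining the hypersurfaces as sets. They give a finite morphism $\mathbf P^r\to\mathbf P^r$, which restricts to a finite morphism $\pi:\mathbf P^r\setminus D\to\mathbf G_m^r$. If some set of integral points is dense, then $\pi$ is unramified by (i).

In that case the pull-back of $\bigwedge dX_i/X_i$ has no zeros or poles outside $D$, and has a simple pole along each component of $D$. So the reduced divisor $D$ has degree $r+1$. No two of the hypersurfaces share a component, since their total intersection is empty. Hence they are all hyperplanes, contrary to the assumption. ∎

**Remark 1.** Theorem 3 also applies to different bases. Let $f$ be as in that theorem, and let $a_1,\ldots,a_r>1$ be multiplicatively independent integers. Take $v$ archimedean. On a translate of a proper subtorus, at least one exponent of $(a_1^{-n_1},\ldots,a_r^{-n_r})$ is constant. So $f(a_1^{-n_1},\ldots,a_r^{-n_r},Y)$ is irreducible over $K$ as soon as $\min n_i$ is large, whatever the ratios $n_i/n_j$.

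**Remark 2.** For each parity of $n$, the Fibonacci number $F_n$ is a Laurent polynomial in the $n$-th power of the golden ratio. Theorem 2 therefore describes the solutions of any equation $f(F_{n_1},\ldots,F_{n_r},y)=0$ monic in $y$. The same holds for any binary recurrence whose roots are real quadratic units.

**Remark 3.** We do not prove Vojta's conjecture for unit groups of higher rank. Rank one is used in the proof of Theorem 1, where it provides a single place at which, after a monomial change of variables, all the coordinates are small in the sense of Theorem 3. No such place exists for the equation $y^2=(2+i)^n+(2-i)^n+1$ proposed in [Z], and our method does not reach it.
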